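\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\normalfont(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Ez}{\mathbb{E}_0}
\newcommand{\acts}{\curvearrowright}

\title{Strong orbit equivalence of Cantor actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the strong orbit equivalence theorem of Giordano, Putnam and Skau beyond the integers. Two free minimal Cantor actions of $\Z^d$, or more generally of polycyclic or locally nilpotent groups, have isomorphic ordered groups of coinvariants exactly when some orbit equivalence between them preserves equidecomposability of clopen sets. The coinvariants may have torsion and infinitesimals. For arbitrary countable amenable groups, we show that if two free minimal Cantor actions are orbit equivalent, then every isomorphism of their ordered coinvariants is induced by an orbit equivalence.

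The main tool is an absorption theorem for AF relations in which the absorbing homeomorphism is approximately inner. We also show that in higher rank one cannot ask for orbit cocycles with finitely many discontinuities.
\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}
\setcounter{theorem}{0}

\noindent The basic algebraic invariant of a minimal action $G\acts X$ on a Cantor space is its group of \emph{coinvariants}
\[
H_0(G,X)=C(X,\Z)/\langle f-f\circ g : f\in C(X,\Z),\ g\in G\rangle ,
\]
ordered by the classes of nonnegative functions and with order unit $[1_X]$. For $G=\Z$ this is the ordered $K_0$-group of the crossed product.

Giordano, Putnam and Skau gave two dynamical interpretations of this invariant for minimal homeomorphisms \cite[Theorems~2.1 and~2.2]{GPS95}. Its quotient by the infinitesimals, which records only the invariant measures, classifies systems up to \emph{orbit equivalence}, that is, up to homeomorphisms that carry orbits onto orbits. The whole ordered group classifies them up to \emph{strong} orbit equivalence, meaning that each of the two orbit cocycles has at most one discontinuity.

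The first theorem was extended to $\Z^2$ and then to $\Z^d$ by Giordano, Matui, Putnam and Skau \cite{GMPS08,GMPS10}. As far as we know, the second has had no counterpart for any $d\geq2$. The passage to higher rank goes through an AF model, and is obtained by absorption, which changes the coinvariants. This loss cannot be repaired by choosing a better AF model, since the coinvariants of a $\Z^2$-action can have torsion \cite{Mat08b}.

There are results that retain the coinvariants, and results that retain the orbits. Following Krieger \cite{Kri80}, one can implement an isomorphism of coinvariants by a homeomorphism if one does not ask it to respect all orbits; compare approximate conjugacy in \cite{LM05}. For arbitrary amenable groups, Elliott and Niu \cite{EN26} recently implemented affine homeomorphisms of measure simplices by orbit equivalences defined off universally null sets. The problem that we solve here is to retain all of the coinvariants and all of the orbits at once.

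Recall that two clopen sets are \emph{equidecomposable} if one can be cut into finitely many clopen pieces whose translates partition the other.

\begin{definition}\label{def:intro}
An orbit equivalence $\varphi\colon X\to Y$ between free minimal Cantor actions $G\acts X$ and $H\acts Y$ is \emph{strong} if, for all clopen $A,B\subset X$, the sets $A$ and $B$ are equidecomposable if and only if $\varphi(A)$ and $\varphi(B)$ are.
\end{definition}

For amenable groups, this says that $\varphi$ conjugates the closures of the topological full groups, or equivalently that $[1_A]\mapsto[1_{\varphi(A)}]$ defines an isomorphism of the coinvariants (Proposition~\ref{prop:strong}). In that case we say that $\varphi$ \emph{induces} this isomorphism. Our first theorem holds for all amenable groups.

\begin{theorem}\label{thm:introB}
Let $G\acts X$ and $H\acts Y$ be free minimal Cantor actions of countably infinite amenable groups. If the actions are orbit equivalent, then every unital order isomorphism $H_0(G,X)\to H_0(H,Y)$ is induced by a strong orbit equivalence.
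\end{theorem}

In particular, every unital order automorphism of $H_0(G,X)$ comes from a homeomorphism of $X$ that permutes the orbits.

Let $\Ez$ denote eventual equality on $\{0,1\}^\N$. We call an equivalence relation on a compact space \emph{tame} if it is the pullback of $\Ez$ under a continuous injection. The orbit relation of a free Cantor action is tame when the group is locally nilpotent \cite{SS24} or polycyclic (\cite[Section~10]{CJMST23}; see also \cite[Theorems~2.23 and~2.35]{KJ26}). For $\Z^d$ this goes back to Gao and Jackson \cite{GJ15}. For tame actions, the hypothesis of orbit equivalence can be dropped.

\begin{theorem}\label{thm:introC}
Let $G\acts X$ and $H\acts Y$ be free minimal Cantor actions of countably infinite amenable groups with tame orbit relations; for instance, let each of $G$ and $H$ be polycyclic or locally nilpotent. The following are equivalent:
\begin{enumerate}
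\item $H_0(G,X)$ and $H_0(H,Y)$ are isomorphic as ordered groups with order unit.
\item The actions are strongly orbit equivalent.
\end{enumerate}
Moreover, every unital order isomorphism is induced by a strong orbit equivalence.
\end{theorem}

For $G=H=\Z$, Theorem~\ref{thm:introC} and \cite[Theorem~2.1]{GPS95} show that Definition~\ref{def:intro} gives the classical equivalence relation on minimal homeomorphisms. In higher rank, the coinvariants decide whether an action has a one-dimensional model.

\begin{corollary}\label{cor:introD}
An action as in Theorem~\ref{thm:introC} is strongly orbit equivalent to a minimal homeomorphism if and only if its group of coinvariants is torsion-free.
\end{corollary}

In both theorems the orbit cocycles can be taken to be locally constant outside closed sets that are null for all invariant measures. These sets cannot be finite in general, so the original definition of strong orbit equivalence does have to be modified.

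\begin{proposition}\label{prop:introE}
Let $d\geq2$. For every orbit equivalence from a free minimal Cantor action of $\Z^d$ to a minimal homeomorphism, the orbit cocycle of some standard generator has infinitely many discontinuities.
\end{proposition}

We do not settle the conjecture that every free minimal Cantor action of an amenable group is orbit equivalent to a minimal homeomorphism. If it holds, then all these actions are tame and Theorem~\ref{thm:introC} covers them.

Our proofs build on several known ideas. Large AF subrelations go back to Forrest \cite{For00}, and the back-and-forth argument is Krieger's. The strategy of splitting an AF relation along infinitely many copies of a small closed set, and then shifting the copies, comes from the absorption theorems in \cite{GPS04,Mat08a,Put10,MR23}.

We use these ideas as follows. We first build one AF relation that lies inside both orbit relations and is compatible with the given isomorphism. We then change the orbit structure using only approximately inner homeomorphisms of that relation, which act trivially on both groups of coinvariants. For this we split and absorb along closed sets that need not satisfy any \'etale or transversality condition. In Theorem~\ref{thm:introB}, the given orbit equivalence is used only on a closed null set, so it need not be related to the isomorphism that we want to induce.

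\section{Strong orbit equivalence}
\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\setcounter{theorem}{0}

\noindent We work with equivalence relations rather than actions, so that AF relations are covered as well. Throughout, $X$ and $Y$ are Cantor spaces. For an equivalence relation $R$ we write $[Z]_R$ for the saturation of a set $Z$ and $R|_Z$ for the restriction to $Z$. For a map $f$ we put $f(R)=\{(f(x),f(y)):(x,y)\in R\}$.

An \emph{\'etale relation} on $X$ is an equivalence relation $\G$ with a second countable, locally compact Hausdorff topology that makes it an \'etale groupoid with unit space $X$. The orbit relation of a free action carries the topology of $G\times X$. A \emph{$\G$-map} is a homeomorphism between clopen subsets of $X$ whose graph is compact and open in $\G$. The $\G$-maps from $X$ onto $X$ form the topological full group $[[\G]]$. We let $H_0(\G)$ be the quotient of $C(X,\Z)$ by the subgroup generated by the functions $1_A-1_{\gamma(A)}$, where $\gamma$ is a $\G$-map with domain $A$. We order it as in the introduction and write $[A]$ for $[1_A]$.

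Let $M(\G)$ be the compact set of Borel probability measures preserved by all $\G$-maps. These measures are preserved by all Borel partial bijections with graph in $\G$, so $M(\G)$ does not depend on the topology of $\G$. If $\G$ is minimal, they have full support and no atoms. In that case, a nonzero positive class $\xi$ satisfies $\mu(\xi)>0$ for all $\mu\in M(\G)$. A closed set is \emph{$\G$-thin} if it is null for all $\mu\in M(\G)$. By Dini's theorem, a thin set has clopen neighbourhoods of uniformly small measure.

An \emph{elementary} relation is a compact open subrelation $P\subset\G$ that contains the diagonal. Its topology is the one inherited from $X\times X$, and its classes are finite. For $\mu\in M(\G)$ and a Borel set $B$ we have
\begin{equation}\label{eq:average}
\mu(B)=\int_X\frac{|B\cap[x]_P|}{|[x]_P|}\,d\mu(x).
\end{equation}

A clopen partition is \emph{adapted} to $P$ if every $P$-class meets every atom at most once, and the set of atoms met by $[x]_P$ depends only on the atom of $x$. The atoms are then grouped into \emph{$P$-towers}. For atoms $A,B$ in the same tower, $P\cap(A\times B)$ is the graph of a $\G$-map from $A$ onto $B$.

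Given finitely many elementary relations contained in an elementary relation $Q$, every clopen partition has a refinement adapted to all of them and to $Q$. Indeed, first refine until each $Q$-class meets each atom at most once. Then separate points according to the set of atoms met by their $Q$-class and the way each of the smaller relations links these atoms.

For a compact set $C\subset\G$ and a finite set $O\subset X$, put
\[
\partial_CO=\{x\in O:(x,y)\in C\text{ for some }y\notin O\}.
\]
An elementary relation is \emph{$(C,\varepsilon)$-invariant} if $|\partial_CO|<\varepsilon|O|$ for each of its classes $O$. The relation $\G$ is \emph{almost finite} \cite{Mat12} if it has such an elementary subrelation for all $C$ and $\varepsilon>0$. It is \emph{AF} if it is an increasing union of elementary relations. AF relations are almost finite. We will use the following two results.

\begin{theorem}\label{thm:quoted}
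\begin{enumerate}
\item \textup{(\cite[Corollary~7.1]{GL26}, with \cite[Theorem~10.2]{Ker20})} The orbit relation of a free Cantor action of a countably infinite amenable group is almost finite.
\item \textup{(\cite[Theorem~6.12]{Mat12})} If $\G$ is minimal and almost finite, and $A,B$ are clopen sets with $[A]=[B]$ in $H_0(\G)$, then there is a $\G$-map from $A$ onto $B$.
\end{enumerate}
\end{theorem}

For elementary amenable groups, which include all the examples in Theorem~\ref{thm:introC}, part (i) is due to Kerr and Naryshkin \cite{KN21}. For the rest of this section, $\G$ and $\Hh$ are minimal almost finite relations on $X$ and $Y$.

\begin{lemma}\label{lem:average}
The set $M(\G)$ is nonempty. If $f\in C(X,\mathbb R)$ satisfies $\mu(f)>0$ for all $\mu\in M(\G)$, then there are $C$ and $\varepsilon$ such that $\sum_{x\in O}f(x)>0$ for every class $O$ of every $(C,\varepsilon)$-invariant elementary relation.
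\end{lemma}

\begin{proof}
Let $(C_n)$ be an increasing sequence of compact open sets covering $\G$, and let $O_n$ be finite sets with $|\partial_{C_n}O_n|<|O_n|/n$. For a $\G$-map from $A$ onto $B$ and all large $n$, the numbers $|O_n\cap A|$ and $|O_n\cap B|$ differ by at most $|\partial_{C_n}O_n|$. Hence every weak$^*$ cluster point of the uniform measures on the $O_n$ lies in $M(\G)$. This proves the first claim. If the second failed, we could choose the $O_n$ with $\sum_{O_n}f\leq0$, and a cluster point $\mu$ would satisfy $\mu(f)\leq0$.
\end{proof}

\begin{lemma}\label{lem:enlarge}
Let $P\subset\G$ be elementary, let $C\subset\G$ be compact and let $\varepsilon>0$. Then $P$ is contained in a $(C,\varepsilon)$-invariant elementary relation.
\end{lemma}

\begin{proof}
Choose a partition adapted to $P$ and one atom in each tower. Let $\rho(x)$ be the point of $[x]_P$ that lies in a chosen atom, and let $k$ bound the sizes of the $P$-classes. Put
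\[
D=P\cup\{(x,z):(x,y)\in C\text{ and }(y,z)\in P\text{ for some }y\}.
\]
Take a $(D,\delta)$-invariant elementary relation $K$, and let $Q$ consist of the pairs $(x,y)$ with $(\rho(x),\rho(y))\in K$. Then $Q$ is elementary and contains $P$.

A class of $Q$ has the form $O=\rho^{-1}(O_0)$, where $O_0$ is a class of $K$. Put $I=O_0\setminus\partial_DO_0$. By the choice of $D$ we have $I\subset O\setminus\partial_CO$. Every $x\in O\setminus I$ is $P$-equivalent to a point of $\partial_DO_0$, namely to $x$ itself if $x\in O_0$ and to $\rho(x)$ otherwise. Thus $|\partial_CO|\leq k\delta|O_0|$, while $|O|\geq(1-\delta)|O_0|$. It suffices to take $\delta$ small.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $B\subset Y$ be clopen, and let $\xi_1,\dots,\xi_n\in H_0(\Hh)$ be nonzero positive classes with sum $[B]$. Let $W_1,\dots,W_n\subset B$ be pairwise disjoint, possibly empty, thin sets. Then $B$ has a clopen partition $B_1,\dots,B_n$ with $[B_i]=\xi_i$ and $W_i\subset B_i$.
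\end{lemma}

\begin{proof}
Suppose first that $D$ is clopen and that $\eta=[f]$ satisfies $0<\mu(\eta)<\mu(D)$ for all $\mu\in M(\Hh)$. We claim that $\eta$ is the class of a clopen subset of $D$. By Lemma~\ref{lem:average}, there is an elementary relation $P$ with $0<\sum_Of<|O\cap D|$ for each class $O$. Take an adapted partition on whose atoms $f$ and $1_D$ are constant. In each tower, select $\sum_Of$ atoms contained in $D$, where $O$ is any class running through that tower. The atoms of a tower all have the same class, so the union of the selected atoms has class $\eta$.

Now choose pairwise disjoint clopen sets $N_i$ with $W_i\subset N_i\subset B$ and $\mu(N_i)<\mu(\xi_i)$ for all $\mu$. The classes $\eta_i=\xi_i-[N_i]$ are strictly positive on $M(\Hh)$, and their sum is the class of $B\setminus\bigcup_iN_i$. Using the claim, remove from this set successively clopen sets $D_1,\dots,D_{n-1}$ of classes $\eta_1,\dots,\eta_{n-1}$. The remainder $D_n$ has class $\eta_n$. Put $B_i=N_i\cup D_i$.
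\end{proof}

A homeomorphism of $X$ is \emph{approximately inner} for $\G$ if it is a uniform limit of elements of $[[\G]]$. Two clopen sets are \emph{equidecomposable} if there is a $\G$-map from one onto the other.

\begin{proposition}\label{prop:strong}
A homeomorphism $h$ of $X$ is approximately inner if and only if $[h(A)]=[A]$ for all clopen $A$. For a homeomorphism $\varphi\colon X\to Y$, the following are equivalent:
\begin{enumerate}
\item $\varphi$ and $\varphi^{-1}$ preserve equidecomposability of clopen sets.
\item $[A]\mapsto[\varphi(A)]$ defines a unital order isomorphism $H_0(\G)\to H_0(\Hh)$.
\item $\varphi$ conjugates the closure of $[[\G]]$ onto the closure of $[[\Hh]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\gamma\in[[\G]]$ is close enough to $h$, then $\gamma(A)=h(A)$, so $[h(A)]=[A]$. Conversely, suppose that $h$ preserves classes. For a clopen partition $(A_i)$, Theorem~\ref{thm:quoted}(ii) gives $\G$-maps from $A_i$ onto $h(A_i)$. Together they form an element of $[[\G]]$, which is close to $h$ if the partition is fine.

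The implication (i)$\Rightarrow$(ii) follows from the definition of $H_0$, and (ii)$\Rightarrow$(iii) from the first paragraph. Assume (iii), and let $A,B\subset X$ be equidecomposable. Their complements have the same class, so Theorem~\ref{thm:quoted}(ii) gives $\gamma\in[[\G]]$ with $\gamma(A)=B$. As $\varphi\gamma\varphi^{-1}$ is approximately inner, $[\varphi(A)]=[\varphi(B)]$. These two sets are therefore equidecomposable. The same argument applies to $\varphi^{-1}$.
\end{proof}

\begin{definition}\label{def:regular}
An orbit equivalence $\varphi$ from $\G$ to $\Hh$ is \emph{regular} if it maps some open subrelation $\G_0\subset\G$ homeomorphically onto an open subrelation of $\Hh$, where $\G_0$ agrees with $\G$ outside a $\G$-invariant Borel set that is null for all measures in $M(\G)$.
\end{definition}

Orbit equivalences carry $M(\G)$ onto $M(\Hh)$, so inverses of regular orbit equivalences are regular. By intersecting open subrelations we see that compositions are regular too. For free actions and $g\in G$, the orbit cocycle $c(g,\cdot)$, defined by $\varphi(gx)=c(g,x)\varphi(x)$, is then locally constant on the open conull set $\{x:(x,gx)\in\G_0\}$.

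\section{Matching towers}

\noindent We need two back-and-forth constructions, and we treat them together. Fix minimal almost finite relations $\G$ on $X$ and $\Hh$ on $Y$, and a unital order isomorphism $\theta\colon H_0(\G)\to H_0(\Hh)$. Fix also possibly empty thin sets $W\subset X$ and $W'\subset Y$, and a homeomorphism $\sigma\colon W\to W'$.

\begin{definition}
A \emph{matching} consists of elementary relations $P\subset\G$ and $P'\subset\Hh$, partitions $\Pp$ and $\Pp'$ adapted to them, and a bijection $A\mapsto A'$ from $\Pp$ to $\Pp'$ such that:
\begin{enumerate}
\item $P$-towers correspond to $P'$-towers;
\item $[A']=\theta[A]$ and $A'\cap W'=\sigma(A\cap W)$ for all $A\in\Pp$;
\item at most one atom in each $P$-tower meets $W$.
\end{enumerate}
A matching $(Q,\Qq,Q',\Qq')$ \emph{extends} this one if the following hold: $P\subset Q$ and $P'\subset Q'$; the partitions $\Qq,\Qq'$ refine $\Pp,\Pp'$ and are also adapted to $P,P'$; the bijections respect inclusions of atoms; and the $P$-towers of $\Qq$ correspond to the $P'$-towers of $\Qq'$.
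\end{definition}

The definition is symmetric in the two sides. The diagonals with the trivial partitions form a matching.

\begin{lemma}\label{lem:extend}
Let $(P,\Pp,P',\Pp')$ be a matching. Let $Q\subset\G$ be an elementary relation containing $P$, each of whose classes has at most one point in $W$. Then the matching has an extension $(Q,\Qq,Q',\Qq')$ in which $\Qq$ has arbitrarily small mesh.
\end{lemma}

\begin{proof}
The set of off-diagonal pairs in $Q$ is compact and misses $W\times W$. So $W$ has a clopen neighbourhood that meets each $Q$-class at most once. Let $\Qq$ be a fine refinement of $\Pp$, adapted to $P$ and $Q$, in which this neighbourhood is a union of atoms. Then at most one atom in each $Q$-tower meets $W$.

In each $P$-tower of $\Pp$ choose an atom $A$, taking the one that meets $W$ if there is one. Let $A_1,\dots,A_n$ be the atoms of $\Qq$ in $A$. By Lemma~\ref{lem:cut}, we can partition $A'$ into clopen sets $A_i'$ with $[A_i']=\theta[A_i]$ and $A_i'\cap W'=\sigma(A_i\cap W)$.

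Let $B$ be another atom in the tower of $A$, and let $\gamma\colon A\to B$ and $\gamma'\colon A'\to B'$ be the maps given by $P$ and $P'$. The atoms of $\Qq$ in $B$ are the sets $\gamma(A_i)$, and we put $\gamma(A_i)'=\gamma'(A_i')$. These sets miss $W$ and $W'$, respectively. We obtain a partition $\Qq'$ adapted to $P'$ and a bijection $\Qq\to\Qq'$ that satisfies (ii) and matches $P$-towers with $P'$-towers.

Each $Q$-tower of $\Qq$ is a union of $P$-towers. Choose atoms $B_0,\dots,B_k$, one from each of these. They have the same class, and hence so do $B_0',\dots,B_k'$. By Theorem~\ref{thm:quoted}(ii), there are $\Hh$-maps from $B_0'$ onto each of $B_1',\dots,B_k'$. Let $Q'$ be generated by $P'$ and these maps, for all $Q$-towers. Then $Q'$ is elementary, $\Qq'$ is adapted to it, and its towers correspond to those of $Q$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $(P_n,\Pp_n,P_n',\Pp_n')$ be a sequence of matchings, each extending the previous one, such that the meshes of $\Pp_n$ and $\Pp_n'$ tend to zero. Then there is a homeomorphism $\psi\colon X\to Y$ that extends $\sigma$, induces $\theta$, and satisfies $\psi(P_n)=P_n'$ for all $n$.
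\end{lemma}

\begin{proof}
There is a unique homeomorphism with $\psi(A)=A'$ for every atom $A$ of every $\Pp_n$. It extends $\sigma$ and induces $\theta$ by condition (ii).

Fix $n$. For $m>n$, two atoms of $\Pp_m$ are linked by $P_n$ if and only if they are linked by $P_{m-1}$ and the atoms of $\Pp_{m-1}$ containing them are linked by $P_n$. This holds because a $P_{m-1}$-class meets each atom of $\Pp_{m-1}$ at most once. By induction, the $m$-th bijection matches $P_n$-towers with $P_n'$-towers.

So if $(x,y)\in P_n$, then for all $m\geq n$ the atom of $\Pp_m'$ containing $\psi(y)$ meets the finite set $[\psi(x)]_{P_n'}$. Hence $(\psi(x),\psi(y))\in P_n'$. The reverse inclusion follows by symmetry.
\end{proof}

The first application is a relative form of Krieger's theorem; compare \cite{GPS04,Put10,MR23}. We include the proof because we need the extension to be approximately inner. A closed set is \emph{$F$-sparse} if it meets each $F$-class at most once.

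\begin{proposition}\label{prop:krieger}
Let $F$ be a minimal AF relation on $X$. Then $F$-sparse sets are $F$-thin. Every homeomorphism between two $F$-sparse sets extends to an approximately inner homeomorphism that is an automorphism of the \'etale relation $F$.
\end{proposition}

\begin{proof}
By minimality and compactness, for every $k$ there is an elementary subrelation of $F$ all of whose classes have at least $k$ points. So sparse sets are thin by \eqref{eq:average}.

Now take $\G=\Hh=F$ and $\theta=\mathrm{id}$. Apply Lemma~\ref{lem:extend} alternately on the two sides, in such a way that both $(P_n)$ and $(P_n')$ exhaust $F$ and both meshes tend to zero. The homeomorphism from Lemma~\ref{lem:limit} is an automorphism of $F$, and it is approximately inner by Proposition~\ref{prop:strong}.
\end{proof}

\begin{definition}\label{def:along}
Let $E$ be a minimal AF relation on $X$, let $R\supset E$ be a countable Borel equivalence relation, and let $Z$ be closed. We say that $R$ \emph{extends $E$ along $Z$} if $Z$ is $E$-thin and every $E$-class that misses $Z$ is an $R$-class.
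\end{definition}

\begin{remark}\label{rem:along}
Suppose that $R$ extends $E$ along $Z$. We record three immediate consequences.
\begin{enumerate}
\item The set $[Z]_E$ is $R$-invariant and null for all measures in $M(E)$, and $R$ agrees with $E$ outside it. Hence $R$ and $E$ have the same invariant measures.
\item The relation $R$ is generated by $E$ and $R|_Z$. So if $R'$ extends $E'$ along $Z'$, and $f$ is a homeomorphism with $f(E)=E'$, $f(Z)=Z'$ and $f(R|_Z)=R'|_{Z'}$, then $f(R)=R'$.
\item If in addition $E$ extends a minimal AF relation $F$ along $W\supset Z$, then $R$ extends $F$ along $W$.
\end{enumerate}
\end{remark}

The second application produces an AF relation common to $\G$ and $\Hh$.

\begin{proposition}\label{prop:core}
There are a homeomorphism $\psi\colon X\to Y$ inducing $\theta$, a minimal AF relation $E$ on $X$ and a closed set $Z\subset X$ with the following property. The relation $E$ is an open subrelation of both $\G$ and $\psi^{-1}(\Hh)$, and both of these extend $E$ along $Z$.
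\end{proposition}

\begin{proof}
Take $W=W'=\emptyset$. Let $(C_n)$ and $(C_n')$ be increasing sequences of compact open sets covering $\G$ and $\Hh$. Using Lemmas~\ref{lem:enlarge} and~\ref{lem:extend} alternately on the two sides, construct successive extensions of matchings with meshes tending to zero. Arrange that $P_n$ is $(C_n,1/n)$-invariant for odd $n$, and that $P_n'$ is $(C_n',1/n)$-invariant for even $n$. Let $\psi$ be given by Lemma~\ref{lem:limit}, and use it to identify $Y$ with $X$. Then $E=\bigcup_nP_n$ is an AF relation that is open in both $\G$ and $\Hh$.

Let $V$ be a nonempty open set. By minimality of $\G$ and compactness, for all large $n$ every $x\in X$ has some $y\in V$ with $(x,y)\in C_n$. For odd $n$, each $P_n$-class $O$ contains a point outside $\partial_{C_n}O$, so for large odd $n$ each $P_n$-class meets $V$. Thus $E$ is minimal.

Let $Z_k$ be the set of $x$ such that $(x,y)$ lies in $C_k\setminus E$ or in $C_k'\setminus E$ for some $y$. This set is closed. For odd $n\geq k$, the part coming from $C_k$ makes up less than a $1/n$ fraction of each $P_n$-class. The same holds for the part coming from $C_k'$ and even $n\geq k$. So $Z_k$ is $E$-thin by \eqref{eq:average}. An $E$-class that misses all the $Z_k$ is both a $\G$-class and an $\Hh$-class.

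It remains to replace the $Z_k$ by a single closed set. Choose clopen sets $V_k$ decreasing to a point $x_0$. Since $E$ is minimal, there are finitely many $E$-maps with ranges in $V_k$ whose domains cover $X$. The union $\widetilde Z_k\subset V_k$ of the images of $Z_k$ under these maps is $E$-thin and has the same $E$-saturation as $Z_k$. Then $Z=\{x_0\}\cup\bigcup_k\widetilde Z_k$ is closed and has the required properties.
\end{proof}

\section{Approximately inner absorption}

\noindent We first show that a minimal AF relation can be split along any thin set, so that the set becomes sparse.

\begin{proposition}\label{prop:split}
Let $E$ be a minimal AF relation on $X$, and let $W$ be $E$-thin. There is a minimal AF relation $F$, open in $E$, such that $W$ is $F$-sparse and $E$ extends $F$ along $W$.
\end{proposition}

\begin{proof}
We first choose clopen sets $X=U_0\supset U_1\supset\cdots$ with intersection $W$, and elementary relations $Q_0\subset Q_1\subset\cdots$ with union $E$, where $Q_0$ is the diagonal. For $m\geq1$ we require that every $Q_m$-class $O$ is $1/m$-dense, and that
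\begin{equation}\label{eq:spare}
O\text{ contains at least $|O\cap U_m|$ classes of $Q_{m-1}$ that miss }U_m.
\end{equation}
To arrange this, let $k$ bound the sizes of the $Q_{m-1}$-classes. Take $U_m$ so close to $W$ that $\mu(U_m)<1/(2k)$ for all $\mu\in M(E)$, and put $S=[U_m]_{Q_{m-1}}$. The function $1-1_S-k1_{U_m}$ has positive integral for all these $\mu$. By Lemma~\ref{lem:average}, every large enough $Q_m$ satisfies $|O\setminus S|>k|O\cap U_m|$ for each class $O$, and this gives \eqref{eq:spare}. The density condition holds for large $Q_m$ by minimality.

We now construct increasing elementary relations $P_m\subset Q_m$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item A $Q_m$-class that misses $U_m$ is a $P_m$-class. Inside a $Q_m$-class that meets $U_m$, every $P_m$-class contains exactly one point of $U_m$. We call it the \emph{$m$-anchor} of that class and of its points.
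\item For $m\geq1$, every $P_m$-class contains a $Q_{m-1}$-class.
\item If $j\leq m$ and a $Q_j$-class $C$ meets $U_m$, then the $m$-anchors of all points of $C$ lie in $C$.
\item If $j\leq m$ and a $Q_j$-class $C$ misses $U_m$, then $C$ lies in a single $P_m$-class.
\end{enumerate}

Let $P_0=Q_0$, and suppose that $P_{m-1}$ is given. Take a partition adapted to $Q_0,\dots,Q_m$ and $P_{m-1}$, in which $U_{m-1}$ and $U_m$ are unions of atoms. Order its atoms. This orders every $Q_m$-class. All the choices below are made once for each $Q_m$-tower, so the resulting relation is elementary.

Declare each $Q_m$-class that misses $U_m$ to be a $P_m$-class. Let $O$ be a $Q_m$-class that meets $U_m$. By \eqref{eq:spare}, we can reserve for each point of $O\cap U_m$ its own $Q_{m-1}$-class in $O$ that misses $U_m$. We assign each $P_{m-1}$-class $D\subset O$ to a point of $O\cap U_m$ as follows.
\begin{itemize}
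\item If $D$ lies in a reserved class, assign it to the point for which that class is reserved.
\item Otherwise, let $u$ be the $(m-1)$-anchor of $D$, or any point of $D$ if it has no anchor. Take the least $i$ such that $[u]_{Q_i}$ meets $U_m$, and assign $D$ to the first point of $[u]_{Q_i}\cap U_m$.
\end{itemize}
The $P_m$-classes in $O$ are the unions of the classes $D$ assigned to the same point. If $D$ contains a point of $U_m$, that point is its $(m-1)$-anchor and $D$ is assigned to it. This proves (a), and (b) follows from the reservations.

Properties (c) and (d) are clear for $j=m$, so let $j<m$. Suppose that $C$ meets $U_m$. By induction, the points of $C$ have their $(m-1)$-anchors in $C$. The $Q_{m-1}$-class containing $C$ is not reserved, so the second rule applies, with $i\leq j$. This proves (c).

Now suppose that $C$ misses $U_m$. Property (d) follows by induction if $C$ misses $U_{m-1}$. It is also clear if the $Q_m$-class containing $C$ misses $U_m$, or if $C$ lies in a reserved class. In the remaining case, the points of $C$ have their $(m-1)$-anchors in $C$, and the second rule applies to all of them with $i>j$. The class $[u]_{Q_i}$ is then the same for all these anchors $u$, which proves (d).

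Put $F=\bigcup_mP_m$. By (b) it is minimal. By (a) the set $W$ is $F$-sparse, and hence $F$-thin by Proposition~\ref{prop:krieger}. Finally, let $x\in X$ and $C=[x]_{Q_j}$. Since $C$ is finite, $C\cap U_m=C\cap W$ for large $m$. If $C$ meets $W$, then $[x]_F$ meets $W$ by (c). If it does not, then $C\subset[x]_F$ by (d). So if $[x]_F$ misses $W$, it contains $[x]_{Q_j}$ for every $j$ and equals $[x]_E$.
\end{proof}

We will need the following form of the Glimm--Effros theorem \cite[Theorem~3.4.5]{BK96}. If a group acts by homeomorphisms on a perfect Polish space, with a dense orbit and a meagre orbit relation, then $\Ez$ is the pullback of the orbit relation under a continuous injection.

\begin{theorem}\label{thm:absorb}
Let $E$ be a minimal AF relation on $X$, and let $R$ and $R'$ both extend $E$ along $Z$. Suppose that $R|_Z$ and $R'|_Z$ are tame. Then there is a homeomorphism $h$, approximately inner for $E$, with $h(R)=R'$. If $R$ and $R'$ are \'etale and contain $E$ as an open subrelation, then $h$ can be chosen to be regular.
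\end{theorem}

\begin{proof}
We may assume that $Z\neq\emptyset$. Thin sets are nowhere dense, so $X_0=X\setminus[Z]_E$ is a dense $G_\delta$ set. The countable group $[[E]]$ acts on the perfect Polish space $X_0$, and its orbits are the $E$-classes, which are countable and dense. Hence there is a continuous injection $e\colon\{0,1\}^\N\to X_0$ that pulls $E$ back to $\Ez$. For $\mu\in M(E)$, the pullback of $\mu$ under $e$ is a finite $\Ez$-invariant measure, so it is a multiple of Haar measure. Thus $e$ maps compact Haar null sets to $E$-thin sets.

Interleaving coordinates identifies $\Ez$ with $\Ez\times\Ez$, and we regard $e$ as a map on pairs of sequences. Let $\iota_+,\iota_-\colon Z\to\{0,1\}^\N$ witness the tameness of $R|_Z$ and $R'|_Z$, respectively. For $i\in\Z\setminus\{0\}$, choose sequences $c_i$ that are pairwise $\Ez$-inequivalent, are not eventually zero, and tend to $0^\infty$ as $|i|\to\infty$. Define a map $j$ on the one-point compactification of $Z\times\Z$ by
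\[
j(z,0)=z,\qquad
j(z,i)=e\big(0^{|i|}\iota_{\operatorname{sign}(i)}(z),\,c_i\big)\quad(i\neq0),\qquad
j(\infty)=e(0^\infty,0^\infty).
\]
This map is continuous and injective. Its image $W$ is $E$-thin, since the second coordinate takes only countably many values.

On the invariant set $X_0$, the relations $R$, $R'$ and $E$ agree. So different copies $j(Z\times\{i\})$ are unrelated under both $R$ and $R'$, and $j(\infty)$ is related to no other point of $W$. On the $i$-th copy, $R$ restricts to a copy of $R|_Z$ when $i\geq0$, and of $R'|_Z$ when $i\leq-1$. The relation $R'$ restricts to a copy of $R|_Z$ when $i\geq1$, and of $R'|_Z$ when $i\leq0$. Therefore the shift
\[
\sigma\colon W\to W,\qquad \sigma(j(z,i))=j(z,i+1),\qquad\sigma(j(\infty))=j(\infty),
\]
is a homeomorphism with $\sigma(R|_W)=R'|_W$.

Let $F$ be obtained from $E$ and $W$ by Proposition~\ref{prop:split}. By Remark~\ref{rem:along}(iii), both $R$ and $R'$ extend $F$ along $W$. By Proposition~\ref{prop:krieger}, $\sigma$ extends to an automorphism $h$ of $F$ that is approximately inner for $F$, and hence for $E$. Remark~\ref{rem:along}(ii) gives $h(R)=R'$. In the \'etale case, $F$ is open in both $R$ and $R'$, and it witnesses regularity by Remark~\ref{rem:along}(i).
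\end{proof}

\begin{remark}\label{rem:AFtame}
Every AF relation is tame. Indeed, it is tail equivalence on the path space of a Bratteli diagram \cite{GPS04}, and one can code the edges at each level by distinct binary words of a common length.
\end{remark}

\section{Main results and consequences}

\noindent Theorems~\ref{thm:introB} and~\ref{thm:introC} follow from the next result, together with Theorem~\ref{thm:quoted}(i) and Proposition~\ref{prop:strong}.

\begin{theorem}\label{thm:main}
Let $\G$ and $\Hh$ be minimal almost finite relations on Cantor spaces $X$ and $Y$, and let $\theta\colon H_0(\G)\to H_0(\Hh)$ be a unital order isomorphism. Assume that either
\begin{enumerate}
\item $\G$ and $\Hh$ are both tame, or
\item $\G$ and $\Hh$ are orbit equivalent.
\end{enumerate}
Then $\theta$ is induced by a regular orbit equivalence.
\end{theorem}

\begin{proof}
Take $\psi$, $E$ and $Z$ from Proposition~\ref{prop:core}, and identify $Y$ with $X$ by means of $\psi$. Then the identity map of $X$ induces $\theta$. Since $[[E]]\subset[[\G]]$, a homeomorphism that is approximately inner for $E$ also induces $\theta$. So it suffices to find a regular orbit equivalence $f$ from $\G$ to $\Hh$ that is approximately inner for $E$. In case (i), Theorem~\ref{thm:absorb} provides one.

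In case (ii), let $\varphi_0$ be a homeomorphism of $X$ with $\varphi_0(\G)=\Hh$. By Remark~\ref{rem:along}(i) we have $M(\G)=M(E)=M(\Hh)$, so $\varphi_0$ permutes the measures in $M(E)$. The closed sets
\[
W_1=Z\cup\varphi_0^{-1}(Z)\quad\text{and}\quad W_2=\varphi_0(W_1)
\]
are therefore $E$-thin, and both contain $Z$. For $i=1,2$, let $F_i$ be obtained from $E$ and $W_i$ by Proposition~\ref{prop:split}. Then $\G$ extends $F_1$ along $W_1$, and $\Hh$ extends $F_2$ along $W_2$.

The relations $F_i$ and $E$ both extend $F_i$ along $W_i$, and they are tame by Remark~\ref{rem:AFtame}. Theorem~\ref{thm:absorb} gives a regular orbit equivalence $h_i$ from $F_i$ to $E$ that is approximately inner for $F_i$, and hence for $E$. Put $h=h_2^{-1}h_1$. Then $h(F_1)=F_2$, so the closed set $h(W_1)$ is $F_2$-sparse. By Proposition~\ref{prop:krieger}, the homeomorphism
\[
\varphi_0h^{-1}\colon h(W_1)\to W_2
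\]
extends to an automorphism $k$ of $F_2$ that is approximately inner for $F_2$, and hence for $E$.

Let $f=kh$. This map is approximately inner for $E$, carries $F_1$ onto $F_2$, and agrees with $\varphi_0$ on $W_1$. In particular, it carries $\G|_{W_1}$ onto $\Hh|_{W_2}$. By Remark~\ref{rem:along}(ii), $f(\G)=\Hh$.

As a composition of regular orbit equivalences, $f$ is regular from $F_1$ to $F_2$. These relations are open in $\G$ and $\Hh$, and they agree with $\G$ and $\Hh$ outside invariant null sets. So $f$ is regular from $\G$ to $\Hh$ as well.
\end{proof}

For actions of $\Z^d$ and $\Z^{d'}$, one can also deduce Theorem~\ref{thm:introC} from case (ii) and \cite{GMPS10}, without appealing to the tameness results quoted in the introduction.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, every homeomorphism $X\to Y$ that induces $\theta$ is a uniform limit of strong orbit equivalences inducing $\theta$.
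\end{corollary}

\begin{proof}
Let $\chi$ be such a homeomorphism, and let $\varphi$ be given by Theorem~\ref{thm:main}. By Proposition~\ref{prop:strong}, $\varphi^{-1}\chi$ is a uniform limit of elements $\gamma_n\in[[\G]]$. The maps $\varphi\gamma_n$ are as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:introD}]
The ordered groups with order unit that arise as coinvariants of minimal Cantor homeomorphisms are exactly the simple non-cyclic dimension groups \cite{HPS92}. These are torsion-free, which proves necessity. For sufficiency, let $\G$ be the orbit relation of the action. By Theorem~\ref{thm:introC}, it is enough to show that $H_0(\G)$ is such a dimension group whenever it is torsion-free.

If $\mu(\xi)>0$ for all $\mu\in M(\G)$, then $\xi$ is positive. To see this, apply Lemma~\ref{lem:average} to a representative of $\xi$ and move its sum over each tower to a single atom. Thus the nonzero positive classes are exactly those that are strictly positive on $M(\G)$. It follows that $H_0(\G)$ is simple, and that it is unperforated if it is torsion-free. It is not cyclic, since there are nonempty clopen sets of arbitrarily small measure.

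It remains to check Riesz decomposition. Let $f,g_1,g_2\in C(X,\Z)$ be nonnegative with $[f]\leq[g_1]+[g_2]$. If equality holds, there is nothing to prove. Otherwise, Lemma~\ref{lem:average} gives an elementary relation and an adapted partition such that the three functions are constant on atoms, and their sums $a,b_1,b_2$ over each tower satisfy $a\leq b_1+b_2$. In each tower write $a=a_1+a_2$ with $0\leq a_i\leq b_i$. Let $\xi_i$ be the sum, over all towers, of $a_i$ times the class of one atom. Then $[f]=\xi_1+\xi_2$ and $0\leq\xi_i\leq[g_i]$. Hence $H_0(\G)$ is a dimension group \cite{EHS80}.
\end{proof}

\section{Discontinuities of orbit cocycles}

\noindent We finish by explaining why strong orbit equivalence in higher rank cannot be defined by counting discontinuities.

\begin{proof}[Proof of Proposition~\ref{prop:introE}]
Let $\varphi$ be the orbit equivalence, and let $c\colon\Z^d\times X\to\Z$ be its cocycle. Suppose that $c(e_i,\cdot)$ has finitely many discontinuities for each standard generator $e_i$. Let $D$ be the finite set of endpoints of the corresponding edges $(x,e_ix)$.

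Each orbit is a copy of the Cayley graph of $\Z^d$. Since $d\geq2$, removing finitely many vertices from this graph leaves one infinite component and finitely many further vertices. So there is a finite set $D'\supset D$ such that any two points of an orbit that lie outside $D'$ are joined by a path avoiding $D$. By the cocycle identity, $c(g,\cdot)$ is locally constant at $x$ whenever $x,gx\notin D'$.

Choose a nonempty clopen set $V$ that misses $D'$. By minimality there is $r$ such that every point lies within word distance $r$ of $V$. The set of pairs $(g,x)$ with $|g|\leq2r+1$ and $x,gx\in V$ is compact, so $|c|$ is bounded on it by some $L$.

Fix $x_0\in V$. A point of $V$ within distance $n$ of $x_0$ can be reached from $x_0$ in at most $n$ steps that have length at most $2r+1$ and stay in $V$. Its image under $\varphi$ therefore lies within distance $Ln$ of $\varphi(x_0)$ in the $\Z$-orbit. So the ball of radius $n$ around $x_0$ contains at most $2Ln+1$ points of $V$. But every point is within distance $r$ of $V$, so the number of these points grows like $n^d$. This is a contradiction.
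\end{proof}

\begin{remark}
The coinvariants of a free $\Z^d$-odometer form a subgroup of $\mathbb Q$. By Corollary~\ref{cor:introD}, such an odometer is strongly orbit equivalent to a minimal homeomorphism, and by Theorem~\ref{thm:main} the discontinuities of each cocycle can be confined to a thin set. For $d\geq2$, Proposition~\ref{prop:introE} shows that these sets cannot all be finite.
\end{remark}

\end{document}
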